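\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\WW}{\mathcal W}
\newcommand{\FF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\ZZ}{\mathcal Z}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Minimal surfaces with curved thin obstacles]{Optimal regularity of minimal surfaces with curved lower dimensional obstacles}
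\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider De Giorgi's Plateau problem with a thin obstacle, namely a hypersurface with boundary in $\R^n$. We show that near the edge of the obstacle every solution is $C^{1,1/2}$ up to the contact set, in every dimension, as soon as the obstacle is $C^{1,\alpha}$ with $\alpha>1/2$. For curved obstacles the best previous result was the $C^{1,1/2-}$ estimate of Fern\'andez-Real and Serra, for $C^{1,1}$ obstacles. The exponent and the threshold are both sharp, and we find the exact modulus of continuity of the normal. We also prove that the free boundary is $C^{1,\gamma}$ near its nondegenerate points.

The estimates are universal and hold for all even elliptic integrands, for which no monotonicity formula is available. The key step is to lift the problem to the universal cover of the complement of the edge. There the constraint becomes an error term, and global solutions can be classified with barriers.
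\end{abstract}

\maketitle

\section{Introduction}

\subsection{Minimal surfaces with thin obstacles}
This paper deals with the behaviour of a soap film near the edge of a lower dimensional obstacle. The question is the last of three related problems, which we list together with what is known about them. We write $B_1'$ for the unit ball of $\R^{n-1}$.

\begin{itemize}
\item The Signorini problem:
\[
\min\Big\{\int_{B_1'}|\nabla v|^2\ :\ v\ge\psi\text{ on }\{x_{n-1}=0\},\ v=g\text{ on }\de B_1'\Big\}.
\]
Solutions are $C^{1,1/2}$ on each side of the hyperplane \cite{AC04}, and in general no better. The free boundary is regular near points of order $3/2$ \cite{ACS08}. R\"uland and Shi \cite{RS17} showed that the exponent $1/2$ persists for $C^{1,\alpha}$ obstacles and $C^{0,\alpha}$ coefficients if $\alpha>1/2$, and that a logarithm can be lost if $\alpha=1/2$.

\item The nonparametric problem, in which $|\nabla v|^2$ is replaced by $\sqrt{1+|\nabla v|^2}$. For $\psi=0$ and even data, Focardi and Spadaro \cite{FS20} proved $C^{1,1/2}$ regularity and the rectifiability of the free boundary. Abbatiello, Andreucci and Spadaro \cite{AAS24} extended the $C^{1,1/2}$ estimate to a class of rotationally invariant energies, again with $\psi=0$; see also \cite{DFS21,Sta26}. Both \cite{FS20} and \cite{AAS24} leave open the case of a nonconstant obstacle.

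\item The Plateau problem with a thin obstacle:
\begin{equation}\label{eq.pb}
\min\big\{P(E;B_1)\ :\ E\supset\OO,\ E\setminus B_1=E_\circ\setminus B_1\big\},
\end{equation}
where $P$ is the perimeter, $\OO=\Phi(\{x_{n-1}=0,\ x_n\le0\})$, and $\Phi$ is a diffeomorphism of $\R^n$.
\end{itemize}

Problem \eqref{eq.pb} was formulated by De Giorgi \cite{DG73}, and De Acutis \cite{DeA79} studied its solutions away from the edge of $\OO$. The regularity at the edge is due to Fern\'andez-Real and Serra \cite{FRS20}. For $\Phi\in C^{1,1}$ they proved that $\de E$ is $C^{1,\gamma}$ up to the contact set for every $\gamma<1/2$. They also observed that their result can be combined with \cite{FS20} to reach $\gamma=1/2$ when $\Phi={\rm id}$. For curved obstacles the endpoint was not known, as far as we are aware. We prove it here, under the weakest possible H\"older assumption on $\Phi$.

\begin{thm}\label{thm.generic}
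Let $n\ge2$, let $\Phi\in C^{1,\alpha}$ with $\alpha>1/2$, and let $E$ solve \eqref{eq.pb}. Then, near the edge of $\OO$, $\de E$ is $C^{1,1/2}$ up to the contact set from each side. The same holds if the perimeter is replaced by any even elliptic integrand. For $n\ge3$ the statement is false when $\alpha=1/2$.
\end{thm}

The next subsections make this precise.

\subsection{The notion of solution}
We say that $\Psi(x,\nu)$ is a \emph{$\lambda$-elliptic integrand} if it is even and one-homogeneous in $\nu$, if $\|\Psi\|_{C^{2,1}(\R^n\times\mathbb S^{n-1})}\le\lambda$, and if
\[
\Psi(x,\nu)\ge\lambda^{-1},\qquad D^2_\nu\Psi(x,\nu)e\cdot e\ge\lambda^{-1}\qquad\text{for all unit vectors }e\perp\nu .
\]
The perimeter corresponds to $\Psi=|\nu|$. The area of a smooth Riemannian metric is locally of this form too.

We treat thin and wedge-shaped obstacles together. For $\vartheta\in[0,\pi/2]$ let
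\[
\Lambda^\vartheta:=\{x_n\le0,\ |x_{n-1}|\cos\vartheta\le|x_n|\sin\vartheta\},\qquad L:=\{x_{n-1}=x_n=0\}.
\]
The \emph{obstacle} is $\OO:=\Phi(\Lambda^\vartheta)$ and its \emph{edge} is $\Gamma:=\Phi(L)$. The thin case is $\vartheta=0$. Since the perimeter does not see a thin obstacle, one uses De Giorgi's relaxed functional
\[
\FF(E;U):=\int_{\de^*E\cap U}\Psi(x,\nu_E)\,d\HH^{n-1}+2\int_{\OO\cap E^{(0)}\cap U}\Psi(x,\nu_\OO)\,d\HH^{n-1},
\]
where $E^{(0)}$ is the set of points of density zero. The last term is present only if $\vartheta=0$.

\begin{defi}\label{defi.min}
A set $E$ of locally finite perimeter with $|\OO\setminus E|=0$ is a \emph{minimizer} in an open set $\Omega$ if $\FF(E;U)\le\FF(E';U)$ whenever $E\triangle E'\Subset U\Subset\Omega$ and $|\OO\setminus E'|=0$.
\end{defi}

We identify a minimizer $E$ with the union of $\OO$ and the support of $\chi_E$. Thus $\de E$ includes any part of $\OO$ onto which the film collapses from both sides. The \emph{contact set} is $\de E\cap\Gamma$, and the \emph{free boundary} is its boundary relative to $\Gamma$. The solutions of \cite{FRS20} are limits of minimizers as $\vartheta\downarrow0$. They are minimizers with $\vartheta=0$ in the present sense; see \cite[Section 1.4]{FRS20}.

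\subsection{Blow-ups and global solutions}
In \cite{FRS20} blow-ups are cones by the monotonicity formula, and cones are classified by dimension reduction. This route is closed for general $\Psi$. We classify all global solutions instead, homogeneous or not.

\begin{prop}[Classification of global solutions]\label{prop.liouville}
Let $\Psi$ be independent of $x$, let $\Phi={\rm id}$, and let $E\ne\R^n$ be a minimizer in $\R^n$. Then $E$ is a half-space or a convex wedge with edge $L$ (possibly of zero opening).
\end{prop}

There is no restriction on $n$, although without an obstacle singular anisotropic minimizers exist already in $\R^4$ \cite{Mor91}.

\subsection{Optimal regularity near the edge}
We call $\omega:(0,1]\to(0,1]$ an \emph{admissible modulus} if one of the following holds:
\begin{itemize}
\item $\omega(r)=r^\beta$ for some $\beta\in(0,1/2)$;
\item $\omega(1)=1$, $r^{-1/2}\omega(r)$ is nondecreasing, and $r^{-3/4}\omega(r)$ is nonincreasing. In this case we set $\beta:=1/2$.
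\end{itemize}
We put $\omega(r)=r^\beta$ for $r>1$, and define
\[
\omega^*(r):=r^{1/2}\Big(1+\int_r^1\frac{\omega(t)}{t^{3/2}}\,dt\Big),\qquad 0<r\le1.
\]
Our main result is the following.

\begin{thm}[Optimal regularity]\label{thm.main}
Let $n\ge2$ and $\vartheta\in[0,\pi/2]$. Let $\Psi$ be $\lambda$-elliptic, let $\omega$ be admissible, and assume that
\begin{equation}\label{eq.Phi}
\Phi(0)=0,\quad D\Phi(0)={\rm id},\quad|D\Phi(x)-D\Phi(x')|\le\lambda\,\omega(|x-x'|)\ \text{ in }B_1.
\end{equation}
There are positive $r_\circ$ and $C$, depending only on $n$, $\lambda$ and $\beta$, such that every minimizer $E$ in $B_1$ with $\de E\cap B_{r_\circ}\neq\varnothing$ has one of the following two forms in $B_{r_\circ}$.
\begin{enumerate}
\item[(a)] In suitable orthonormal coordinates $(\xi,t)\in\R^{n-1}\times\R$ we have $E=\{t\le u(\xi)\}$ with $|\nabla u|\le1$. The edge projects onto a $C^{1,\omega}$ graph $\Gamma'\subset\R^{n-1}$, and
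\[
|\nabla u(\xi)-\nabla u(\xi')|\le C\omega^*(|\xi-\xi'|)
\]
whenever $\xi,\xi'$ lie on the same side of $\Gamma'$. The gradient can jump across $\Gamma'$ only over the relative interior of the contact set.
\item[(b)] $\de E$ is the union of two hypersurfaces with boundary $\Gamma$. Each of them is, in its own coordinates, a graph over one side of the projection of $\Gamma$, and its gradient has modulus of continuity $C\omega$.
\end{enumerate}
\end{thm}

\begin{rem}
A few comments are in order.
\begin{enumerate}
\item If $\Phi\in C^{1,\alpha}$, the modulus $\omega^*(r)$ is comparable to
\[
r^\alpha\ \ (\alpha<\tfrac12),\qquad r^{1/2}(1+|\log r|)\ \ (\alpha=\tfrac12),\qquad r^{1/2}\ \ (\alpha>\tfrac12).
\]
For $\alpha>3/4$ we simply use $\omega(r)=r^{3/4}$.
\item The set $E$ is not assumed to be close to a wedge or to touch the edge, and the constants do not depend on $\vartheta$.
\item The normalization in \eqref{eq.Phi} can be achieved at any point of $\Gamma$ by an affine change of variables in the domain of $\Phi$ and a similarity of $\R^n$. This only changes $\vartheta$, and it preserves the case $\vartheta=0$.
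\item Near a point of a thin obstacle that is not on $\Gamma$, the problem splits into two problems with a thick obstacle. These are the case $\vartheta=\pi/2$.
\end{enumerate}
\end{rem}

\subsection{On the proof of Theorem \ref{thm.main}}
We lift the complement of $E$ to the universal cover of $\R^n\setminus L$. The two faces of the obstacle become two different flat walls. As for thick obstacles \cite{Tam82}, the lifted set is then an almost minimizer with respect to \emph{all} competitors.

A single barrier shows that a sector of opening larger than $\pi$ which lies on one side of the film, except for a thin tube around $L$, lies on that side all the way to $L$. The quadratic profile of this barrier and the dichotomy (a)--(b) come from \cite{FRS20}. The use of barriers for almost minimizers is in the spirit of \cite{DSS19}.

To prove Proposition \ref{prop.liouville} we combine this barrier with a Hopf-type argument at the extreme angles of the film. That argument goes back to Hardt \cite{Har77} and Hardt--Simon \cite{HS79}; see also \cite{DPM15}. Related recent results are the flat boundary blow-ups of Novack and Resende \cite{NR26} and the half-space theorem of Yang \cite{Yan26}. By compactness, the film is then made of one or two Lipschitz graphs with small constant, at a universal scale.

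These graphs may still stick to the faces of the obstacle. We show that the force exerted by the faces is the divergence of a field with modulus $\omega$, and absorb it into the operator. What remains is a quasilinear Signorini problem. We reach the exponent $1/2$ with the Weiss energy, which was used for linear problems with H\"older coefficients in \cite{RS17}. To obtain the exact modulus we bound this energy from below, by an epiperimetric inequality valid for energies of both signs.

\subsection{The free boundary and sharpness}
The same energy also describes the free boundary.

\begin{thm}\label{thm.fb}
In the setting of Theorem \ref{thm.main}, let $n\ge3$ and $\omega(r)=r^\alpha$ with $\alpha\in(\frac12,\frac34]$. There is $\gamma=\gamma(n,\alpha)>0$ such that at every free boundary point $z\in B_{r_\circ}$ the surface $\de E$ has a tangent hyperplane $T_z$, and $m(r):=\sup_{\de E\cap B_r(z)}\dist(\cdot,T_z)$ satisfies one of the following:
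\begin{enumerate}
\item[(i)] $m(r)=O(r^{3/2+\gamma})$ as $r\downarrow0$;
\item[(ii)] $\liminf_{r\downarrow0}r^{-3/2}m(r)>0$, and near $z$ the free boundary is a $C^{1,\gamma}$ manifold of dimension $n-3$.
\end{enumerate}
\end{thm}

We do not study the size of the set of points of type (i). Finally, the modulus $\omega^*$ cannot be improved for any $\omega$, even for the perimeter.

\begin{prop}\label{prop.sharp}
Let $n\ge3$, $\Psi=|\nu|$, $\vartheta=0$, and let $\omega$ be admissible. There are $\Phi$ satisfying \eqref{eq.Phi} for some $\lambda$, a minimizer $E=\{x_n\le u(x')\}$ near the origin, and $c>0$, such that
\[
|\nabla u(re_{n-2})-\nabla u(0)|\ge c\,\omega^*(r)\qquad\text{for small }r>0.
\]
\end{prop}

Hence all minimizers for all $C^{1,\omega}$ obstacles are $C^{1,1/2}$ if and only if $\int_0^1\omega(t)t^{-3/2}\,dt<\infty$. Theorem \ref{thm.generic} follows from Theorem \ref{thm.main} and Proposition \ref{prop.sharp}.

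\subsection{Organization of the paper}
Section \ref{sec.2} sets up the problem on the cover, and Section \ref{sec.3} contains the barriers. In Section \ref{sec.4} we prove Proposition \ref{prop.liouville} and deduce the dichotomy. Section \ref{sec.5} treats the quasilinear Signorini problem. Theorems \ref{thm.main} and \ref{thm.fb} are proved in Section \ref{sec.6}, and Proposition \ref{prop.sharp} in Section \ref{sec.7}.

\section{Notation and preliminary results}\label{sec.2}

\subsection{Conventions and notation}
Unless we say otherwise, constants depend only on $n$, $\lambda$ and $\beta$. For sets of finite perimeter we refer to \cite{Mag12}.

An admissible modulus has $r^{-\beta}\omega$ nondecreasing and $r^{-3/4}\omega$ nonincreasing. Also, $r^{-1/2}\omega^*$ is nonincreasing, $\omega\le C\omega^*$, and
\begin{equation}\label{eq.omega}
\int_0^r\frac{\omega(t)}t\,dt+r\int_r^\infty\frac{\omega(t)}{t^2}\,dt\le C\omega(r),\qquad\int_0^r\frac{\omega^*(t)}t\,dt\le C\omega^*(r).
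\end{equation}

Let $\MM:=\R^{n-2}\times(0,\infty)\times\R$, with coordinates $(y,\rho,\phi)$, and let
\[
\Pi:\MM\to\R^n\setminus L,\qquad\Pi(y,\rho,\phi):=(y,\rho\sin\phi,-\rho\cos\phi).
\]
We give $\MM$ the flat metric that makes $\Pi$ a local isometry, and we identify its tangent vectors with vectors of $\R^n$. Dilations and translations along $L$ act on $\MM$. For subsets of $\MM$ and a ball $B\subset\R^n$, ``in $B$'' means ``in $\Pi^{-1}(B)$''. The \emph{sectors} are
\[
\WW(\phi_1,\phi_2):=\{\phi_1<\phi<\phi_2\}.
\]
The \emph{coordinates adapted to $\phi_0$} are $(\xi,t)=(y,s,t)$, where $s=\rho\cos(\phi-\phi_0)$ and $t=\rho\sin(\phi-\phi_0)$. They are Euclidean coordinates on any sector of opening at most $2\pi$.

The \emph{lift} of a minimizer $E$ is
\[
F:=\{p\in\WW(\vartheta,2\pi-\vartheta):\Phi(\Pi(p))\notin E\}.
\]
Let $\tilde\Psi(x,\nu):=\Psi(\Phi(x),{\rm cof}D\Phi(x)\,\nu)$. For $G\subset\MM$ we write from now on
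\[
P(G;B):=\int_{\de^*G\cap\Pi^{-1}(B)}\tilde\Psi(\Pi(p),\nu_G)\,d\HH^{n-1}.
\]
Then $\FF(E;\Phi(B))=P(F;B)$. Indeed, $L$ is $\HH^{n-1}$-null. If $\vartheta=0$, the obstacle is covered by the two walls $\{\phi=0\}$ and $\{\phi=2\pi\}$, and a point of $\OO\cap E^{(0)}$ contributes to both. So $E$ is a minimizer exactly when $F$ minimizes $P$ among subsets of $\WW(\vartheta,2\pi-\vartheta)$.

A \emph{competitor} for $F$ in $B$ is any $G\subset\MM$ of finite perimeter in $B$ such that $\Pi(F\triangle G)\Subset B$ and $\phi$ is bounded on $F\triangle G$. By the density estimates below, minimizing sets can be taken open, with boundary equal to the support of the perimeter measure. We always do so.

\begin{defi}
For $\eta\in[0,1]$, $\cA(\eta)$ is the class of lifts of minimizers in $\Phi(B_1)$, for any $\vartheta$ and any $\lambda$-elliptic $\Psi$ and $\Phi$ such that $|D_x\Psi|\le\eta$ for $|\nu|=1$ and
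\[
|D\Phi-{\rm id}|\le\tfrac12,\qquad|D\Phi(x)-D\Phi(x')|\le\eta|x-x'|^\beta\quad\text{in }B_1.
\]
An \emph{entire minimizer} is a set $F\subset\WW(0,2\pi)$ that minimizes, in every ball and among all competitors, an elliptic integrand independent of $x$.
\end{defi}

If $F\in\cA(\eta)$, $z\in L$ and $B_r(z)\subset B_1$, then $(F-z)/r\in\cA(\eta r^\beta)$. Entire minimizers belong to $\cA(0)$, with $\lambda$ replaced by their ellipticity constant.

\subsection{Preliminary results}
All comparisons will be made through the following calibration inequality.

\begin{lem}\label{lem.calib}
Let $P_0$ be the perimeter of an elliptic integrand $\Psi_0(\nu)$. Let $G\subset\MM$ have finite perimeter in $B$, and let $V\subset\MM$ be open with Lipschitz boundary. Assume that $D:=G\cap V$ has $\Pi(D)\Subset B$ and that $\phi$ is bounded on $D$. Let $X$ be a $C^1$ field near $\overline D$, with bounded divergence, such that $X\cdot\nu\le\Psi_0(\nu)$ for all $\nu$ and $X\cdot\nu_V=-\Psi_0(\nu_V)$ on $\de V\cap\overline D$. Then
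\[
P_0(G\setminus D;B)+\int_D\dv X\le P_0(G;B).
\]
\end{lem}

\begin{proof}
Up to a null set, $\de^*D=S_1\cup S_2$. Here $S_1\subset\de^*G$ is the part where $\nu_D=\nu_G$, and $S_2\subset\de V$ consists of points of density one for $G$. Moreover $\de^*(G\setminus D)=(\de^*G\setminus S_1)\cup S_2$. The divergence theorem gives
\begin{equation}\label{eq.S12}
\int_D\dv X\le\int_{S_1}\Psi_0-\int_{S_2}\Psi_0 .
\end{equation}
There is no contribution from $L$, since a cutoff at distance $r$ from $L$ produces an error at most $Cr^{-1}|D\cap\{\rho<r\}|=O(r)$.
\end{proof}

\begin{lem}\label{lem.almost}
Let $F\in\cA(\eta)$ and $B=B_r(x)\subset B_1$. Then $P(F;B)\le Cr^{n-1}$, and every competitor $G$ in $B$ satisfies
\begin{equation}\label{eq.almost}
P(F;B)\le P(G;B)+C\eta r^\beta\,|D\chi_F-D\chi_G|(\Pi^{-1}(B)).
\end{equation}
If the integrand does not depend on $x$, a set that minimizes among the subsets of some sector minimizes among all competitors.
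\end{lem}

\begin{proof}
The area bound follows by removing balls from $F$.

Suppose that $F$ minimizes among subsets of $\WW=\WW(\phi_1,\phi_2)$, and let $\Psi_0=\tilde\Psi(x,\cdot)$. Apply \eqref{eq.S12} to $G$ with $V=\{\phi>\phi_2\}$ and the constant field $X=\nabla\Psi_0(-\nu_V)$. Do the same with $V=\{\phi<\phi_1\}$. We find that, in passing from $G$ to $G\cap\WW$, a surface $S_1$ is replaced by a surface of no larger $\Psi_0$-area. Since $F\subset\WW$, almost every point of $S_1$ is either outside $\de^*F$ or has $\nu_G=-\nu_F$. Hence $\HH^{n-1}(S_1)\le|D\chi_F-D\chi_G|(\Pi^{-1}(B))$.

Finally, $|\tilde\Psi-\Psi_0|\le C\eta r^\beta$ in $B$ for unit normals, and $P(F;B)\le P(G\cap\WW;B)$. This proves both remaining claims.
\end{proof}

In a ball of $\MM$ on which $\Pi$ is injective, \eqref{eq.almost} says that $\Phi(\Pi(F))$ is an almost minimizer of $\Psi$ with gauge $C\eta r^\beta$. This holds whether or not the ball meets the walls. The density estimates and the $\eps$-regularity theorem for almost minimizers therefore apply to this set. Pulled back by $\Phi$, they read as follows.

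\begin{prop}[\cite{Alm76,Bom82,DS02}]\label{prop.int}
\leavevmode
\begin{enumerate}
\item[(i)] Let $F\in\cA(\eta)$ with $\eta$ small. If $p\in\de F$, $r\le\rho(p)/2$, and the ball $B_r(p)\subset\MM$ lies over $B_1$, then $F$ and its complement both have volume at least $cr^n$ in $B_r(p)$. Moreover $\HH^{n-1}(\de F\setminus\de^*F)=0$ in $B_1$.
\item[(ii)] Let $F_k\in\cA(\eta_k)$ with $\eta_k\to0$. Suppose that $F_k$ converges in $L^1$ to a half-space in some ball of $\MM$ lying over $B_1$. Then, on compact subsets of that ball, $\de F_k$ is $C^1$ for large $k$ and its normal converges uniformly to that of the half-space.
\end{enumerate}
The same statements hold for minimizers without obstacle in balls of $\R^n$.
\end{prop}

\begin{lem}\label{lem.compact}
Let $F_k\in\cA(1)$, $z_k\in L\cap B_{1/2}$ and $r_k\downarrow0$. A subsequence of $\tilde F_k:=(F_k-z_k)/r_k$ converges, in $L^1$ over every ball, to an entire minimizer $F$. On each compact subset of $\MM\setminus\de F$, the set $\tilde F_k$ coincides with $F$ for large $k$.
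\end{lem}

\begin{proof}
The area bound gives compactness. Along a subsequence, the rescaled integrands converge locally uniformly to a $C\lambda$-elliptic integrand independent of $x$. Given a competitor for $F$, glue it to $\tilde F_k$ along a sphere on which the traces of $\tilde F_k$ converge in $L^1$. Then \eqref{eq.almost} and lower semicontinuity show that $F$ is minimizing. The last claim follows from Proposition \ref{prop.int}(i).
\end{proof}

In particular, if $F$ is an entire minimizer and $R_k\to\infty$, a subsequence of $F/R_k$ converges to an entire minimizer. We call it a \emph{blow-down} of $F$.

\section{Barriers}\label{sec.3}

The aim of this section is the following proposition. It replaces an inclusion that holds outside a tube around $L$ by one that holds up to $L$.

\begin{prop}\label{prop.sector}
For suitable constants $\eps_\circ$ and $C_\circ$ we have the following. Let $\eps\in(0,\eps_\circ)$, let $F\in\cA(\eps^{2n+2})$, and let $N$ be either $F$ or $\MM\setminus\overline F$. If $\phi_2-\phi_1\ge\pi+2C_\circ\eps$ and
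\[
\WW(\phi_1,\phi_2)\cap\{\rho\ge\eps\}\subset N\quad\text{in }B_1,
\]
then $\WW(\phi_1+C_\circ\eps,\phi_2-C_\circ\eps)\subset N$ in $B_{1/4}$.
\end{prop}

We obtain it by iterating a one-step version.

\begin{lem}\label{lem.step}
For suitable constants $\eps_1$ and $K\ge1$ we have the following. Let $0<\sigma\le\eps\le\eps_1$, let $F\in\cA(\sigma^{2n+2})$, and let $N$ be as above. If $\phi_2-\phi_1\ge\pi+2K\eps$ and $\WW(\phi_1,\phi_2)\cap\{\rho\ge\eps\}\subset N$ in $B_1$, then
\[
\WW(\phi_1+2K\eps,\phi_2-2K\eps)\cap\{\rho\ge\sigma\}\subset N\quad\text{in }B_{1/2}.
\]
\end{lem}

\begin{proof}
Let $p$ be a point of the last set. We may assume that $\rho(p)<\eps$. After a translation along $L$, we have $y(p)=0$ and the hypotheses hold in $B_{1/2}$. We can choose $\phi_0$ with
\[
\phi_1+K\eps\le\phi_0\le\phi_2-\pi-K\eps,\qquad\phi_0+K\eps\le\phi(p)\le\phi_0+\pi-K\eps .
\]
On $\WW(\phi_0-\frac\pi2,\phi_0+\frac{3\pi}2)$, in coordinates adapted to $\phi_0$, let
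\[
b(y,s):=\eps\,(32|y|^2-Ks^2),\qquad V:=\{t>b\}\cap\Pi^{-1}(B_{1/2}),\qquad D:=V\setminus N .
\]
On $V$ we have $t>-K\eps|s|$. Hence $V\subset\WW(\phi_1,\phi_2)$ and $D\subset\{\rho<\eps\}$. On $D$ we then get $32\eps|y|^2<t+K\eps s^2<2\eps$. Thus $\Pi(D)\Subset B_{1/2}$.

Let $\Psi_0=\tilde\Psi(0,\cdot)$ and $X:=\nabla\Psi_0(-\nabla b,1)$. Choosing first $K$ large and then $\eps_1$ small, we have $|\nabla b|\le1$ and, by ellipticity,
\[
\dv X=-\sum_{i,j<n}\de_{ij}\Psi_0(-\nabla b,1)\,\de_{ij}b\ge\eps .
\]
Apply Lemma \ref{lem.calib} to $\MM\setminus N$. Since $\Psi_0$ is even, a set and its complement have the same perimeter. By Lemma \ref{lem.almost} we conclude that
\[
\eps|D|\le C\sigma^{2n+2}.
\]
At $p$ we have $t-b\ge\sigma\sin(K\eps)\ge\sigma^2/2$, so $B_{\sigma^2/4}(p)\subset V$. If $p\notin N$, Proposition \ref{prop.int}(i) gives $|D|\ge c\sigma^{2n}$. Then $c\sigma^{2n+1}\le C\sigma^{2n+2}$, which is false if $\eps_1$ is small.
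\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.sector}]
Fix $z\in L\cap B_{1/4}$. Let $r_j:=2^{-j}$ and $\sigma_j:=\eps r_j^{\beta/(2n+2)}$. Let $a_1:=0$ and $a_{j+1}:=a_j+4K\sigma_{j-1}$, and choose $C_\circ$ so that $a_j\le C_\circ\eps$ for all $j$. We claim that for $j\ge1$
\[
\WW(\phi_1+a_j,\phi_2-a_j)\cap\{\rho\ge2\sigma_{j-1}r_j\}\subset N\quad\text{in }B_{r_j}(z).
\]
For $j=1$ this is the hypothesis. To pass from $j$ to $j+1$, apply Lemma \ref{lem.step} to $(F-z)/r_j\in\cA(\sigma_j^{2n+2})$, with $\sigma_j$ and $2\sigma_{j-1}$ in place of $\sigma$ and $\eps$.

If $p$ has the same $y$ coordinate as $z$ and $\rho(p)<1/4$, we use the claim for the index $j$ with $r_{j+1}\le\rho(p)<r_j$. This proves the proposition.
\end{proof}

The second barrier is of Hopf type.

\begin{lem}\label{lem.hopf}
Let $F\subset\{\phi<\phi_0\}$ be an entire minimizer. Use coordinates adapted to $\phi_0$ on $\{|\phi-\phi_0|<\pi/2\}=\{s>0\}$. Let $q=(\xi_0,0)$ with $\xi_0=(y_0,s_0)$, and assume that $F\cap B_{as_0}(q)=\varnothing$ for some $a\in(0,1)$. Then $F$ does not meet
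\[
\{|\xi-\xi_0|<s_0,\ \ t>-c\,(s_0-|\xi-\xi_0|)\},
\]
where $c>0$ depends only on $a$, $n$ and the integrand.
\end{lem}

\begin{proof}
By scaling, $s_0=1$. Let
\[
b(\xi):=-\eps\big(\max\{|\xi-\xi_0|,a/2\}^{-m}-1\big),\qquad X:=\nabla\Psi_0(-\nabla b,1),
\]
where $\Psi_0$ is the integrand. For $m$ large and then $\eps$ small, we have $b>-a/2$, $|\nabla b|\le1$, and $\dv X>0$ where $|\xi-\xi_0|>a/2$. The set $D:=F\cap\{s>0,\ t>b\}$ lies in $\{b<t<0\}$. So it lies over the annulus $\frac34a\le|\xi-\xi_0|<1$. Lemma \ref{lem.calib} and minimality give $\int_D\dv X\le0$. Since $D$ is open, it is empty.
\end{proof}

\section{Global solutions and dichotomy}\label{sec.4}

We first classify entire minimizers. By Lemma \ref{lem.almost}, the next result contains Proposition \ref{prop.liouville}.

\begin{prop}\label{prop.entire}
Let $F\ne\varnothing$ be an entire minimizer. Set $\phi_-:=\inf_F\phi$, $\phi_+:=\sup_F\phi$ and $\WW:=\WW(\phi_-,\phi_+)$. Then $\phi_+-\phi_-\ge\pi$. If the inequality is strict, then $F=\WW$. Otherwise $F$ is a half-space parallel to the half-space $\WW$.
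\end{prop}

\begin{proof}
We use three steps.

\smallskip\noindent{\bf Step 1: every blow-down $F_\infty=\lim F/R_k$ has trace one, from inside $\WW$, on both walls $\{\phi=\phi_\pm\}$.}
Since $F_\infty\subset\WW$, by Proposition \ref{prop.int}(i) it is enough to show that the walls lie in $\overline{F_\infty}$. Consider the wall $\{\phi=\phi_+\}$, with adapted coordinates, and suppose that one of its points is not in $\overline{F_\infty}$.

By Lemma \ref{lem.hopf}, whenever $(y_0,s_0,0)\notin\overline{F_\infty}$, the whole disc of the wall with that centre and radius $s_0$ misses $\overline{F_\infty}$. A chain of such discs shows that $q:=(0,1,0)\notin\overline{F_\infty}$. By Lemma \ref{lem.compact} there is $a>0$ such that $F$ misses $B_{2aR_k}(R_kq)$ for large $k$.

Now let $(y,s,t)\in F$ with $|\phi-\phi_+|<\pi/2$. Apply Lemma \ref{lem.hopf} to $F$ at the point $(y,R_k,0)$, with $k$ large. We get $t\le-cs$, where $c>0$ does not depend on $(y,s,t)$. This contradicts the definition of $\phi_+$. The other wall is treated in the same way.

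\smallskip\noindent{\bf Step 2: $F_\infty=\WW$ and $\phi_+-\phi_-\ge\pi$.}
We start with an observation.
\begin{itemize}
\item[($*$)] An entire minimizer cannot contain a sector of opening less than $\pi$ on whose two walls its trace from outside the sector is zero.
\end{itemize}
Indeed, remove from the sector the prism $\triangle\times\{|y|<R\}$, where $\triangle$ is a fixed triangle cut from the tip of its cross section. This replaces two sides of $\triangle$ by the third. By the strict triangle inequality for the integrand, the perimeter decreases by $cR^{n-2}-O(R^{n-3})$, which is positive for large $R$.

Let $G:=\WW\setminus\overline{F_\infty}$. By Step 1, $P(F_\infty;B)=P(\WW;B)+P(G;B)$ for every ball $B$. If $G'\subset\WW$ is a competitor for $G$, then $\WW\setminus G'$ is a competitor for $F_\infty$, and $P(\WW\setminus G';B)\le P(\WW;B)+P(G';B)$. So $G$ minimizes among subsets of $\WW$. By Lemma \ref{lem.almost}, $G$ is an entire minimizer.

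Suppose that $G\ne\varnothing$, and let $\phi_-'<\phi_+'$ be its extreme angles. Take blow-downs $G_1$ of $G$ and $F_1$ of $F_\infty$ along the same sequence. Then $F_1=\WW\setminus G_1$ almost everywhere. Step 1 applies to $F_\infty$, whose extreme angles are $\phi_\pm$, and to $G$. Hence $F_1$ has inner trace one on $\{\phi=\phi_\pm\}$, and $G_1$ has inner trace one on $\{\phi=\phi'_\pm\}$. This forces $\phi_-<\phi_-'<\phi_+'<\phi_+$.

The set $F_1$ therefore contains $\WW(\phi_-,\phi_-')$ and $\WW(\phi_+',\phi_+)$, and it has outer trace zero on their walls. Their openings add up to less than $2\pi$, contradicting ($*$). Thus $F_\infty=\WW$, and ($*$) gives $\phi_+-\phi_-\ge\pi$.

\smallskip\noindent{\bf Step 3: conclusion.}
Suppose that $\phi_+-\phi_->\pi$, and let $\eps$ be small. For large $k$, $F/R_k$ contains $\WW(\phi_-+\eps,\phi_+-\eps)\cap\{\rho\ge\eps\}$ in $B_1$. By Proposition \ref{prop.sector}, $F$ contains $\WW(\phi_-+C\eps,\phi_+-C\eps)$ in $B_{R_k/4}$. Letting $k\to\infty$ and then $\eps\to0$, we get $F=\WW$.

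Suppose that $\phi_+-\phi_-=\pi$. Then $\Pi(F)$ minimizes among the subsets of the half-space $\Pi(\WW)$. Intersecting a competitor with this half-space does not increase its perimeter, so $\Pi(F)$ is a minimizer in $\R^n$ without obstacle. Its blow-down is a half-space. Proposition \ref{prop.int}(ii), applied to $\Pi(F)/R_k$, shows that its normal is constant.
\end{proof}

We can now describe every minimizer at a universal scale.

\begin{prop}\label{prop.dichotomy}
Given $\tau\in(0,\frac1{10})$, there is $r_\tau>0$ such that for every $F\in\cA(1)$ we can find $\phi_1,\phi_2$ with
\[
F\subset\WW(\phi_1-\tau,\phi_2+\tau)\quad\text{in }B_{r_\tau},
\]
and such that one of the following holds in $B_{r_\tau}$, where $\nu_i$ is the outer normal of $\WW(\phi_1,\phi_2)$ on $\{\phi=\phi_i\}$.
\begin{enumerate}
\item[(a)] $\phi_2-\phi_1=\pi$, and $\de F$ is a (possibly empty) $C^1$ hypersurface of $\MM$ on which $|\nu_F-\nu_1|\le\tau$.
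\item[(b)] $\phi_2-\phi_1>\pi$ and $\WW(\phi_1+\tau,\phi_2-\tau)\subset F$. For $i=1,2$, the part of $\de F$ in $\{|\phi-\phi_i|\le\tau\}$ is $C^1$ and satisfies $|\nu_F-\nu_i|\le\tau$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that the conclusion fails for $F_k\in\cA(1)$ in $B_{1/k^2}$. Then it fails for $\tilde F_k:=kF_k$ in $B_{1/k}$. By Lemma \ref{lem.compact}, we may assume that $\tilde F_k$ converges to an entire minimizer $F$. Let $N_k:=\MM\setminus\overline{\tilde F_k}$.

Suppose that $F$ is empty or a half-space at positive distance from $L$. Then, in a fixed ball around the origin, $\tilde F_k$ lies in thinner and thinner tubes around $L$. Proposition \ref{prop.sector}, applied to $N_k$ and $\WW(-\pi,3\pi)$, shows that $\tilde F_k$ is empty in a smaller fixed ball. So (a) holds for large $k$, a contradiction.

By Proposition \ref{prop.entire}, it follows that $F=\WW(\phi_1,\phi_2)$ with $\phi_2-\phi_1\ge\pi$. Apply Proposition \ref{prop.sector} to $N_k$ with the sectors $\WW(-3\pi,\phi_1-\eps)$ and $\WW(\phi_2+\eps,5\pi)$. We find $\eps_k\to0$ such that
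\begin{equation}\label{eq.outer}
\tilde F_k\subset\WW(\phi_1-\eps_k,\phi_2+\eps_k)\quad\text{in }B_{1/4}.
\end{equation}
If $\phi_2-\phi_1>\pi$, we also apply it to $\tilde F_k$, and get
\begin{equation}\label{eq.inner}
\WW(\phi_1+\eps_k,\phi_2-\eps_k)\subset\tilde F_k\quad\text{in }B_{1/4}.
\end{equation}

So the regularity or the bound on the normal must fail at some point $p_k\in\de\tilde F_k$ over $B_{1/k}$. Translate along $L$ and dilate so that $y(p_k)=0$ and $\rho(p_k)=1$. A subsequence converges to an entire minimizer $F'$, and $p_k\to p\in\de F'$. If $\phi_2-\phi_1>\pi$, then $F'=\WW(\phi_1,\phi_2)$ by \eqref{eq.outer} and \eqref{eq.inner}. If $\phi_2-\phi_1=\pi$, then $F'\subset\WW(\phi_1,\phi_2)$, so $F'$ is a half-space with normal $\nu_1$ by Proposition \ref{prop.entire}. In both cases Proposition \ref{prop.int}(ii), applied near $p$, gives a contradiction.
\end{proof}

\section{Optimal regularity in the flat configuration}\label{sec.5}

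In this section we work in $\R^d$, $d=n-1$, with points $x=(y,s)$. We write $T:=\{s=0\}$ and $B^\pm_r(x):=B_r(x)\cap\{\pm s>0\}$. Let $A(x,p)$ be a vector field defined for $x\in B_1$ and $|p|\le1$, with $D_pA$ symmetric and
\begin{equation}\label{eq.A}
\begin{gathered}
\lambda^{-1}{\rm id}\le D_pA\le\lambda\,{\rm id},\qquad|D_pA(x,p)-D_pA(x,q)|\le\lambda|p-q|,\\
|A(x,p)-A(x',p)|\le\lambda\,\omega(|x-x'|).
\end{gathered}
\end{equation}
We consider Lipschitz functions $u$ such that, in $B_1$,
\begin{equation}\label{eq.sig}
u\ge0\text{ on }T,\qquad-\dv A(x,\nabla u)=\mu\ge0,\qquad{\rm spt}\,\mu\subset\mathcal C:=T\cap\{u=0\}.
\end{equation}
We denote by $\ZZ$ the boundary of $\mathcal C$ relative to $T$; it is empty if $d=1$. We will prove the following.

\begin{prop}\label{prop.flat}
There is $\tau_\circ>0$ such that, if $u$ solves \eqref{eq.sig} and $|\nabla u|\le\tau_\circ$, then $\nabla u$ has modulus of continuity $C\omega^*$ in $B^+_{1/4}$ and in $B_{1/4}^-$. Moreover, $\nabla u$ is continuous at each point of $T\cap B_{1/4}$ outside the relative interior of $\mathcal C$.
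\end{prop}

Throughout the section we assume that $|\nabla u|\le\tau_\circ$, with $\tau_\circ$ small. We set
\[
\osc_u(U):=\inf_{p\in\R^d}\Big(\frac1{|U|}\int_U|\nabla u-p|^2\Big)^{1/2},\qquad e_u(x,r):=\sum_\pm\osc_u(B_r^\pm(x)).
\]
We begin with the Schauder estimates, in Campanato's form.

\begin{lem}\label{lem.schauder}
Let $B_R(x)\subset B_1$ and $r\le R$. If $\dv A(\cdot,\nabla u)=0$ in $B_R(x)$, then
\[
\osc_u(B_r(x))\le C(r/R)^{7/8}\osc_u(B_R(x))+C\omega(r).
\]
The same holds with $B^+$ in place of $B$ if $x\in\{s\ge0\}$, the equation holds in $B_R^+(x)$, and $u=0$ on $T\cap B_R(x)$.
\end{lem}

\begin{proof}
Let $U$ be a ball, or a half-ball centred on $T$, with centre $x_0$ and radius $r$. Let $p$ be the mean of $\nabla u$ in $U$, and let $a:=D_pA(x_0,0)$. In $U$ we have
\begin{equation}\label{eq.freeze}
A(\cdot,\nabla u)=A(x_0,p)+a(\nabla u-p)+g,\qquad|g|\le C\tau_\circ|\nabla u-p|+C\omega(r).
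\end{equation}
Let $v$ solve $\dv(a\nabla v)=0$ in $U$ with $v=u$ on $\de U$. Then $\|\nabla(u-v)\|_{L^2}\le C\|g\|_{L^2}$, and the oscillation of $\nabla v$ decays linearly. For the concentric set $\theta U$ this gives
\[
\osc_u(\theta U)\le C(\theta+\tau_\circ\theta^{-d/2})\osc_u(U)+C\theta^{-d/2}\omega(r).
\]
Choose $\theta$ and then $\tau_\circ$ so that the first coefficient is at most $\theta^{7/8}$. Now iterate, using that $r^{-3/4}\omega$ is nonincreasing. In the second case we use half-balls for radii above $\dist(x,T)$ and interior balls below it.
\end{proof}

Next we need the $C^{1,1/2}$ estimate with only the oscillation on the right-hand side.

\begin{lem}\label{lem.exact}
Let $v\in H^1(B_1)$ solve the Signorini problem for $\dv(a\nabla v)$ with zero obstacle on $T$, where $a$ is a constant symmetric matrix with $\lambda^{-1}\le a\le\lambda$. Then $[\nabla v]_{C^{1/2}(B_{1/2}^\pm)}\le Ce_v(0,1)$.
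\end{lem}

\begin{proof}
For $\varrho<1$ we have
\begin{equation}\label{eq.AC}
\|v\|_{C^{1,1/2}(B_\varrho^\pm)}\le C_\varrho\|v\|_{L^2(B_1)}.
\end{equation}
This is the theorem of \cite{AC04} (see also \cite[Chapter 9]{PSU12}). To apply it, make a linear change of variables and note that the odd part of $v$ is harmonic.

Suppose that the lemma fails along a sequence $v_k$, normalized by $e_{v_k}(0,1)=1$. Adding a multiple of $s$ changes neither the problem nor the estimate, so we may assume that $\int_{B_1}v_k\,s=0$. By \eqref{eq.AC}, $N_k:=\|v_k\|_{L^2(B_1)}\to\infty$. By Poincar\'e's inequality, a subsequence of $v_k/N_k$ converges in $L^2(B_1)$ to a function $w\not\equiv0$ which is affine on each half-ball. By \eqref{eq.AC} the convergence is locally $C^1$ up to $T$ from each side. So $w$ is continuous, $w\ge0$ on $T\cap B_1$, and $\int w\,s=0$.

If $w\not\equiv0$ on $T$, then $w>0$ on $T\cap\overline{B_{3/4}}$. For large $k$, $v_k$ then solves the equation in $B_{3/4}$. Testing the equation for $\nabla v_k$ shows that its means on the two half-balls differ by at most $C$. The interior estimate then bounds $[\nabla v_k]_{C^{1/2}(B_{1/2})}$.

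If $w\equiv0$ on $T$, then $w$ is a nonzero multiple of $|s|$. For large $k$, $\nabla v_k$ then jumps across $T\cap B_{3/4}$, so $v_k=0$ there. By the trace inequality, the tangential parts of the two means are bounded. The estimate for the Dirichlet problem bounds $[\nabla v_k]_{C^{1/2}(B^\pm_{1/2})}$. Both cases are contradictory.
\end{proof}

\begin{lem}\label{lem.gamma}
Let $0<\gamma<1/2$ with $\gamma\le\beta$. If $\tau_\circ$ is small, depending also on $\gamma$, then solutions of \eqref{eq.sig} satisfy $[\nabla u]_{C^\gamma(B^\pm_{3/4})}\le C_\gamma$. At every $z\in\ZZ\cap B_{3/4}$ the two one-sided gradients coincide and are orthogonal to $T$.
\end{lem}

\begin{proof}
Let $x_0\in T$ and $B_r(x_0)\subset B_1$. Use \eqref{eq.freeze} in both half-balls, with means $p_\pm$. The field equal to $A(x_0,p_\pm)-ap_\pm$ on $B_r^\pm(x_0)$ has the same divergence as $a\nabla(k|s|)$, for a suitable $k\in\R$. So $\tilde u:=u+k|s|$ satisfies
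\[
-\dv(a\nabla\tilde u+g)=\mu,\qquad\tilde u=u\text{ on }T,\qquad e_{\tilde u}=e_u .
\]
Let $v$ solve the Signorini problem for $\dv(a\nabla v)$ in $B_r(x_0)$ with $v=\tilde u$ on the boundary. Adding the two variational inequalities gives $\|\nabla(\tilde u-v)\|_{L^2}\le C\|g\|_{L^2}$. By Lemma \ref{lem.exact},
\[
e_u(x_0,\theta r)\le C(\theta^{1/2}+\tau_\circ\theta^{-d/2})\,e_u(x_0,r)+C\theta^{-d/2}r^\gamma .
\]
We make the first coefficient smaller than $\theta^\gamma/2$ and iterate, obtaining $e_u(x_0,r)\le C_\gamma r^\gamma$. Lemma \ref{lem.schauder} handles the balls that do not meet $T$. Campanato's theorem gives the H\"older estimate.

By Lemma \ref{lem.schauder}, $u$ is $C^1$ near each point of $T\setminus\mathcal C$. Points of $\ZZ$ are limits of such points, so $\nabla u$ does not jump there. They are also minima of $u|_T$, so the tangential gradient vanishes.
\end{proof}

To reach the endpoint we use the Weiss energy
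\[
W(w):=\int_{B_1}|\nabla w|^2-\frac32\int_{\de B_1}w^2 .
\]
Epiperimetric inequalities for $W$ were proved for positive energies in \cite{FS16,GPS16,CSV20} and for negative energies in \cite{Car23}. We need both signs, for functions that are not even in $s$. We give a short proof of this version, based on the decomposition used in \cite{CSV20,Car23}.

\begin{lem}\label{lem.epi}
Let $d\ge2$. There is $\kappa=\kappa(d)\in(0,\frac12)$ with the following property. Let $c$ be Lipschitz on $\de B_1$ and nonnegative on $T$, and let $\hat c$ be its $\frac32$-homogeneous extension. Then there is a Lipschitz $\zeta$, with $\zeta=c$ on $\de B_1$ and $\zeta\ge0$ on $T$, such that
\[
W(\zeta)\le W(\hat c)-\kappa|W(\hat c)|.
\]
\end{lem}

\begin{proof}
Let $\ell:=\frac32(d-\frac12)$, so that $d-1<\ell<2d$. On $H^1(\de B_1)$ define
\[
Q(f_1,f_2):=\int_{\de B_1}\big(\nabla f_1\cdot\nabla f_2-\ell f_1f_2\big),\qquad Q(f):=Q(f,f).
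\]
Then $W(\hat c)=Q(c)/(d+1)$.

For a unit vector $e\in T$ let $h_e:=\re(y\cdot e+i|s|)^{3/2}$. We have $Q(h_e,f)=\int f\,dm_e$, where $m_e$ is a nonzero nonnegative measure on $\de B_1\cap T\cap\{y\cdot e<0\}$. Note that $h_e$ vanishes on this set. Taking $f=y\cdot e$ shows that $\int_{\de B_1}h_e\,(y\cdot e)>0$.

We can therefore choose $k\ge0$ and $e$ so that $c-kh_e$ is orthogonal in $L^2(\de B_1)$ to $y_1,\dots,y_{d-1}$. We then choose $f=a_1s+a_2|s|$ so that
\[
\varphi:=c-kh_e-f
\]
is also orthogonal to $1$ and $s$. The function $\varphi$ contains only spherical harmonics of degree at least two. On each hemisphere, $f$ is a Dirichlet eigenfunction with eigenvalue $d-1$. Hence
\[
\|\varphi\|_{H^1}^2\le CQ(\varphi),\qquad\|f\|_{H^1}^2\le-CQ(f).
\]
Also $Q(h_e)=Q(h_e,f)=0$, and $I:=kQ(h_e,\varphi)=k\int c\,dm_e\ge0$. Therefore
\[
Q(c)=2I+Q(\varphi+f),\qquad J:=Q(c,\varphi-f)=I+Q(\varphi)-Q(f),
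\]
and it follows that $|Q(c)|+\|\varphi-f\|_{H^1}^2\le CJ$.

Fix a nonzero $\chi\in C_c^\infty(0,1)$ with $0\le\chi(r)\le r^{3/2}$. For $t\in(0,1)$ put
\[
\zeta(x):=\hat c(x)-t\,\chi(|x|)\,(\varphi-f)(x/|x|).
\]
On $T$ we have $\varphi-f=c-kh_e\le c$, so $\zeta\ge0$ there. Integrating in polar coordinates,
\[
W(\zeta)\le W(\hat c)-2tJ\int_0^1\chi(r)r^{d-3/2}\,dr+Ct^2J .
\]
A small dimensional choice of $t$ concludes the proof.
\end{proof}

Assume now that $\beta=1/2$. Then $\delta(r):=r^{-1/2}\omega(r)$ is nondecreasing and at most $1$ on $(0,1]$. We fix $\gamma\in[\frac38,\frac12)$ with $1-2\gamma<\kappa$, and take $\tau_\circ$ from Lemma \ref{lem.gamma}.

\begin{lem}\label{lem.growth}
Let $\beta=1/2$ and let $u$ solve \eqref{eq.sig}. Then $\osc_u(B_r(z))\le C\omega^*(r)$ for all $z\in\ZZ\cap B_{5/8}$ and $r\le1/8$.
\end{lem}

\begin{proof}
Let $z=0$, $p:=\nabla u(0)$ and $w:=u-p\cdot x$. By Lemma \ref{lem.gamma}, $w=u$ on $T$ and $|\nabla w|\le C|x|^\gamma$. Expanding $A$ at $(0,p)$ gives $-\dv(a\nabla w+g)=\mu$, where $a=D_pA(0,p)$ and
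\[
|g(x)|\le C\omega(|x|)+C|x|^{2\gamma}\le C\omega(|x|).
\]
After a linear change of variables preserving $T$ we may assume that $a={\rm id}$. It is enough to consider $r\le r_1$, for a small constant $r_1$. Let
\[
w_r(x):=\frac{w(rx)}{r^{3/2}},\qquad g_r(x):=\frac{g(rx)}{r^{1/2}},\qquad W(r):=W(w_r),\qquad H(r):=\int_{\de B_1}w_r^2 .
\]
Note that $|g_r|\le C\delta(r)$ in $B_1$.

\smallskip\noindent{\bf Step 1: a lower bound for $W$.}
If $\zeta$ is Lipschitz, $\zeta=w_r$ on $\de B_1$, and $\zeta\ge0$ on $T$, then $\int_{B_1}(\nabla w_r+g_r)\cdot\nabla(\zeta-w_r)\ge0$. Completing the square gives $W(r)\le W(\zeta)+C\delta(r)^2$.

Let $\hat c_r$ be the $\frac32$-homogeneous extension of $w_r|_{\de B_1}$, and let $Y:=W(\hat c_r)-W(r)$. Lemma \ref{lem.epi} gives $Y\ge\kappa|W(\hat c_r)|-C\delta^2$. Since $|W(r)|\le|W(\hat c_r)|+|Y|$, we deduce that $Y\ge\frac23\kappa|W(r)|-C\delta^2$.

Direct differentiation gives Weiss's identity, which holds for any Lipschitz function and almost every $r$:
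\[
rW'(r)=(d+1)Y+Z(r),\qquad Z(r):=\int_{\de B_1}\big(x\cdot\nabla w_r-\tfrac32w_r\big)^2 .
\]
Hence
\begin{equation}\label{eq.weiss}
rW'(r)\ge\kappa|W(r)|+Z(r)-C\delta(r)^2 .
\end{equation}
In particular $(r^\kappa W)'\ge-Cr^{\kappa-1}\delta^2$. Also $r^\kappa|W(r)|\le Cr^{\kappa+2\gamma-1}\to0$ as $r\downarrow0$. Integrating from $0$, and using that $\delta$ is nondecreasing, we get
\begin{equation}\label{eq.Wlow}
W(r)\ge-C\delta(r)^2 .
\end{equation}

\smallskip\noindent{\bf Step 2: an upper bound for $H$.}
Since $w=0$ on ${\rm spt}\,\mu$, we may test the equation with $w$ in $B_r$. For almost every $r$ this gives
\[
\frac r2H'(r)=W(r)+\int_{B_1}g_r\cdot\nabla w_r-\int_{\de B_1}w_r\,g_r\cdot x\ \ge\ W-C\delta\big(|W|^{1/2}+H^{1/2}\big).
\]
By \eqref{eq.Wlow}, the right-hand side is at least $-C\delta\sqrt{1+H}$. Therefore
\[
\sqrt{1+H(r)}\le C+C\int_r^{r_1}\frac{\delta(t)}t\,dt\le Cr^{-1/2}\omega^*(r).
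\]
So the mean of $w^2$ over $B_{2r}$ is at most $Cr^2\omega^*(r)^2$. Testing the equation with $w$ times the square of a cutoff, the mean of $|\nabla w|^2$ over $B_r$ is at most $C\omega^*(r)^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.flat}]
The last assertion was shown in the proof of Lemma \ref{lem.gamma}. If $\beta<1/2$, the estimate is Lemma \ref{lem.gamma} with $\gamma=\beta$.

Let $\beta=1/2$, $x\in B_{1/2}^+$, and $R:=\min\{\dist(x,\ZZ),1/16\}$. For $R\le r\le1/16$, Lemma \ref{lem.growth} gives $\osc_u(B_r(x))\le C\omega^*(r)$; this is trivial if $R=1/16$. The set $T\cap B_R(x)$ is connected and does not meet $\ZZ$. So it is either disjoint from $\mathcal C$ or contained in it. In both cases Lemma \ref{lem.schauder} gives, for $r<R$,
\[
\osc_u(B_r^+(x))\le C(r/R)^{7/8}\omega^*(R)+C\omega(r)\le C\omega^*(r).
\]
Campanato's argument and \eqref{eq.omega} give the modulus $C\omega^*$ in $B^+_{1/4}$. The other side is identical.
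\end{proof}

\section{Regularity of solutions}\label{sec.6}

We now reduce the geometric problem to the one in Section \ref{sec.5}.

\begin{proof}[Proof of Theorem \ref{thm.main}]
Let $\tau>0$ be a small constant, to be fixed at the end. The constants $C$ below do not depend on $\tau$. We have $\omega(rt)\le r^\beta\omega(t)$ for $r\le1$. So after a dilation depending only on $n,\lambda,\beta,\tau$, we may assume that in $B_1$
\[
|D\Phi-{\rm id}|\le\tau,\qquad|D\Phi(x)-D\Phi(x')|\le\tau\omega(|x-x'|),
\]
and that the lift $F$ satisfies the conclusion of Proposition \ref{prop.dichotomy} in $B_1$. We use coordinates $(\xi,t)=(y,s,t)$ adapted to $\phi_1$. In these coordinates
\[
\Gamma=\{s=\psi_1(y),\ t=\psi_2(y)\},\qquad\Gamma'=\{s=\psi_1(y)\},
\]
where $|\nabla\psi_i|\le C\tau$ and $\nabla\psi_i$ has modulus $C\omega$.

\smallskip\noindent{\bf Step 1: graphs.}
Consider case (a) of Proposition \ref{prop.dichotomy}. If $\de F$ does not meet $B_{1/8}$, then $F$ is empty there and $\de E$ misses $B_{1/16}$. Assume that it does meet $B_{1/8}$. The map $\Pi$ is injective on the closure of $\WW(\phi_1-\tau,\phi_2+\tau)$. So the normal to $\Pi(F)$ is within $\tau$ of $-e_t$ almost everywhere. Thus $\chi_{\Pi(F)}$ is monotone in a cone of directions, and $\Pi(F)$ is the epigraph of a $C\tau$-Lipschitz function. The same is true of its image under $\Phi$. Hence $E=\{t\le u(\xi)\}$ over $\Omega:=B'_{1/2}$, with $|\nabla u|\le C\tau$. Since $\Gamma\subset E$, we have $u\ge\psi_2$ on $\Gamma'$.

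In case (b), the same argument applies in the half-space $\{|\phi-\phi_1|<\pi/2\}$. It shows that the first sheet of $\de F$ is a $C\tau$-Lipschitz graph over $\{s>0\}$, with boundary $L$. Its image under $\Phi\circ\Pi$ is the graph of a $C\tau$-Lipschitz function $u$ over $\Omega:=B_{1/2}'\cap\{s>\psi_1(y)\}$, with $u=\psi_2$ on $\Gamma'$. The second sheet is treated symmetrically.

\smallskip\noindent{\bf Step 2: the equation.}
Let $\mathcal K\subset\Omega$ be the relatively closed set over which the graph touches the obstacle. In case (b) this refers to the wall $\{\phi=\vartheta\}$, the only one that the first sheet can reach. Define
\[
A_0(\xi,p):=\nabla_p\big[\Psi\big((\xi,u(\xi)),(-p,1)\big)\big].
\]
This field satisfies \eqref{eq.A}, with $C$ in place of $\lambda$. For small $\eps>0$, the graph of $u+\eps\varphi$ gives an admissible competitor if $\varphi\ge0$ or if $\varphi$ is supported away from $\mathcal K$. For such Lipschitz, compactly supported $\varphi$ we get $\int A_0(\xi,\nabla u)\cdot\nabla\varphi\ge-C\int|\varphi|$. Therefore
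\[
-\dv A_0(\xi,\nabla u)=\mu_0+h\quad\text{in }\Omega,\qquad\mu_0\ge0,\quad{\rm spt}\,\mu_0\subset\mathcal K,\quad|h|\le C .
\]

\smallskip\noindent{\bf Step 3: the force exerted by the faces.}
Suppose that the graph touches a face of $\OO$ at a point not on $\Gamma$. The face lies below the graph, so its slope at that point is at most $C\tau$. Hence the whole face is the graph of a function $\psi_0\le u$ over one side of $\Gamma'$, where $|\nabla\psi_0|\le C\tau$ and $\nabla\psi_0$ has modulus $C\omega$. Two consequences follow. First, $u=\psi_2$ on $\mathcal K\cap\Gamma'$. Second, on each side of $\Gamma'$ the set $\mathcal K$ is either empty or equal to $\{u=\psi_0\}$ for one such $\psi_0$.

We claim that
\begin{equation}\label{eq.morrey}
\mu_0(B'_r(\xi_0))\le C\omega(r)r^{d-1}\qquad\text{whenever }B'_{2r}(\xi_0)\subset\Omega\setminus\Gamma' .
\end{equation}
Let $\zeta$ be a standard cutoff between $B_r'(\xi_0)$ and $B'_{2r}(\xi_0)$. Put
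\[
p_0:=\nabla\psi_0(\xi_0),\qquad\varphi:=\big(r\omega(r)\zeta-(u-\psi_0)\big)_+ .
\]
Then $0\le\varphi\le r\omega(r)$, and $\varphi=r\omega(r)\zeta$ on $\mathcal K$. On $\{\varphi>0\}$ we have $\nabla\varphi=p_0-\nabla u+O(\omega(r))$. By \eqref{eq.A}, on this set
\[
\big(A_0(\xi,\nabla u)-A_0(\xi_0,p_0)\big)\cdot\nabla\varphi\le-c|\nabla u-p_0|^2+C\omega(r)|\nabla u-p_0|+C\omega(r)^2 .
\]
The right-hand side is at most $C\omega(r)^2$. Testing the equation with $\varphi$, we obtain
\[
r\omega(r)\,\mu_0(B_r'(\xi_0))\le C\omega(r)^2r^d+C\omega(r)r^{d+1},
\]
which gives \eqref{eq.morrey}.

Let $m$ be the restriction of $\mu_0+h$ to $(\Omega\cap B'_{1/3})\setminus\Gamma'$. Consider a ball of radius $r$ within distance $3r$ of $\Gamma'$. Its part at distance about $2^{-j}$ from $\Gamma'$ is covered by $C(2^jr)^{d-1}$ balls of radius $c2^{-j}$ to which \eqref{eq.morrey} applies. Summing over $2^{-j}\le Cr$ and using \eqref{eq.omega}, we get
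\[
|m|(B'_r(\xi))\le C\omega(r)r^{d-1}\qquad\text{for all }\xi\text{ and }r .
\]
Let $G$ be the gradient of the Newtonian potential of $m$, so that $\dv G=m$. Decomposing into dyadic annuli, we find that $|G|\le C$ and, for $r=|\xi-\xi'|$,
\[
|G(\xi)-G(\xi')|\le C\int_0^r\frac{\omega(t)}t\,dt+Cr\int_r^\infty\frac{\omega(t)}{t^2}\,dt\le C\omega(r).
\]
In $\Omega\cap B'_{1/3}$, the measure $-\dv(A_0(\xi,\nabla u)+G)$ is then the restriction of $\mu_0$ to $\mathcal K\cap\Gamma'$. In case (b) it is zero.

\smallskip\noindent{\bf Step 4: flattening the edge.}
Let
\begin{equation}\label{eq.flatten}
\tilde u(y,s):=u(y,s+\psi_1(y))-\psi_2(y).
\end{equation}
The change of variables $\xi=(y,s+\psi_1(y))$ has Jacobian one. We have $\nabla u=M\nabla\tilde u+\nabla\psi_2$, where $M(y)p:=p-p_s\nabla\psi_1(y)$. Define
\[
A((y,s),p):=M^{\rm T}\big(A_0(\xi,Mp+\nabla\psi_2)+G(\xi)\big).
\]
After a fixed dilation, $A$ satisfies \eqref{eq.A} with a constant independent of $\tau$, and $|\nabla\tilde u|\le C\tau$. We now fix $\tau$ so that $C\tau\le\tau_\circ$.

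In case (a), $\tilde u$ solves \eqref{eq.sig}, and Proposition \ref{prop.flat} applies. In case (b), $\tilde u$ solves $\dv A(\cdot,\nabla\tilde u)=0$ in a half-ball and vanishes on $T$. Then Lemma \ref{lem.schauder} and \eqref{eq.omega} give the modulus $C\omega$ for its gradient. Since $\nabla\psi_i$ has modulus $C\omega\le C\omega^*$, these estimates pass to $u$. Undoing the dilations proves the theorem.
\end{proof}

The passage from \eqref{eq.weiss} to the regularity of the free boundary follows the scheme of \cite{FS16,GPS16}.

\begin{proof}[Proof of Theorem \ref{thm.fb}]
Free boundary points occur only in case (a). We work with the function \eqref{eq.flatten}, which we call $u$ again. Let $z\in\ZZ$, and use the notation of Lemma \ref{lem.growth}. Now $\delta(r)=r^\sigma$, with $\sigma:=\alpha-\frac12$.

Let $\kappa_1:=\min\{\kappa,\sigma\}$. By \eqref{eq.weiss}, $(r^{-\kappa_1}W)'\ge-Cr^{2\sigma-\kappa_1-1}$. Integrating over $(r,r_1)$ gives $W(r)\le Cr^{\kappa_1}$. Together with \eqref{eq.weiss} and \eqref{eq.Wlow}, this yields
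\[
\int_{r/2}^rZ(t)\,\frac{dt}t\le Cr^{\kappa_1}.
\]
Since $Z(r)=\|r\de_rw_r\|^2_{L^2(\de B_1)}$, a dyadic sum gives a $\frac32$-homogeneous function $w_0$ with $\|w_r-w_0\|_{L^2(B_1)}\le Cr^{\kappa_1/2}$. By Proposition \ref{prop.flat}, the functions $w_r$ are bounded in $C^{1,1/2}(B_1^\pm)$. Interpolating, we find $\gamma_1=\gamma_1(n,\alpha)\in(0,\sigma]$ with
\[
\|w_r-w_0\|_{C^1(B_1^\pm)}\le Cr^{\gamma_1}.
\]
The limit $w_0$ solves the Signorini problem for the Laplacian. Its odd part is harmonic and $\frac32$-homogeneous, so it vanishes. The even $\frac32$-homogeneous solutions are the functions $kh_e$ with $k\ge0$; see \cite{ACS08} or \cite[Chapter 9]{PSU12}. Thus $w_0=kh_e$.

Undo the linear change of variables. We obtain a vector $V(z)\in T$, with $|V(z)|\le C$ and $V(z)=0$ exactly when $k=0$, such that for $x\in T$
\begin{align}
u(x)&=\big(V(z)\cdot(x-z)\big)_+^{3/2}+O(|x-z|^{3/2+\gamma_1}),\label{eq.exp1}\\
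|[\de_su](x)|&\ge c|V(z)|\big(V(z)\cdot(z-x)\big)_+^{1/2}-C|x-z|^{1/2+\gamma_1}.\label{eq.exp2}
\end{align}
Here $[\de_su]$ is the jump across $T$, and the constants are uniform in $z$.

Since $\psi_i\in C^{1,\alpha}$, the original graph differs from an affine function by $w+O(|x-z|^{1+\alpha})$. So $V(z)=0$ gives alternative (i), and $V(z)\ne0$ gives the lower bound in (ii).

It remains to describe $\ZZ$ near a point $z_0$ with $V(z_0)\ne0$. Compare \eqref{eq.exp1} at two points $z,z'\in\ZZ$, on the ball centred at $z$ with radius $|z-z'|^{1/2}$. This gives $|V(z)-V(z')|\le C|z-z'|^{\gamma_1/3}$. In particular $|V|$ is bounded below near $z_0$. Let $z\in\ZZ$ and $x\in T$ be near $z_0$. By \eqref{eq.exp1} and \eqref{eq.exp2}, with $C$ now depending on $|V(z_0)|$,
\begin{align*}
V(z)\cdot(x-z)>C|x-z|^{1+2\gamma_1/3}&\quad\Longrightarrow\quad u(x)>0,\\
V(z)\cdot(x-z)<-C|x-z|^{1+2\gamma_1/3}&\quad\Longrightarrow\quad[\de_su](x)\ne0 .
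\end{align*}
In the second case $x$ is interior to $\mathcal C$. Consequently, near $z_0$, each line of $T$ parallel to $V(z_0)$ meets $\ZZ$ exactly once. The resulting graph is differentiable, with normal $V/|V|$. It is therefore $C^{1,\gamma}$ with $\gamma=\gamma_1/3$.
\end{proof}

\section{Sharpness of the estimates}\label{sec.7}

For the linear problem, a logarithmic loss at $\alpha=1/2$ was exhibited in \cite{RS17}. Here we need exact minimal surfaces, which we obtain from the Weierstrass representation.

\begin{proof}[Proof of Proposition \ref{prop.sharp}]
We treat $n=3$. For $n>3$ one multiplies all the sets, and extends the calibration, by a factor $\R^{n-3}$. Constants may depend on $\omega$.

\smallskip\noindent{\bf Step 1: a holomorphic function.}
We construct $f$, holomorphic in the upper half-plane and continuous up to $\R$, with $f(0)=0$ and the following properties for small $r>0$:
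\begin{itemize}
\item $f(r)$ is real and $f(r)\ge c\,\omega^*(r)$;
\item $\im f(-r)>0$;
\item the functions $\re f(-r)$ and $f(-r)^2$ have modulus of continuity $C\omega$.
\end{itemize}
If $\beta<1/2$, we take $f(\zeta)=\zeta^\beta$. If $\beta=1/2$, we take
\[
f(\zeta):=\int_0^1\frac{\delta(t)\sqrt\zeta}{\sqrt t\,(\sqrt t+\sqrt\zeta)}\,dt,\qquad\delta(t)=t^{-1/2}\omega(t).
\]
Since $|\sqrt t+\sqrt\zeta|^2\ge t+|\zeta|$, we have $|f|+|\zeta f'|\le C\omega^*(|\zeta|)$. Hence $|(f^2)'|\le C\log^2|\zeta|$ near the origin, and $f^2\in C^{3/4}$. Next, $f(r)\ge\frac12\sqrt r\int_r^1\delta(t)t^{-1}dt\ge c\,\omega^*(r)$. Finally,
\[
f(-r)=\int_0^1\frac{\delta(t)}{\sqrt t}\,\frac r{t+r}\,dt+i\sqrt r\int_0^1\frac{\delta(t)}{t+r}\,dt .
\]
The real part is increasing and concave in $r$, and it is at most $C\omega(r)$ by \eqref{eq.omega}. So it has modulus $C\omega$.

\smallskip\noindent{\bf Step 2: the surface and the obstacle.}
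Let $g:=\sqrt{1-f^2}$ near the origin, with $g(0)=1$. The map
\[
\zeta\longmapsto\Big(\re\int_0^\zeta g,\ \im\zeta,\ \re\int_0^\zeta f\Big)
\]
is harmonic and conformal, because $g^2+(-i)^2+f^2=0$. It is $C^1$ up to the real axis. Near the origin it parametrizes a minimal graph $x_3=u(x_1,x_2)$ over $\{x_2\ge0\}$, with
\[
\de_1u=\frac{\re f}{\re g},\qquad\de_2u=-\im f+\de_1u\,\im g=-\big(1+(\de_1u)^2\big)\im f .
\]
On the half-axis $\{x_2=0,\ x_1>0\}$ we have $\de_2u=0$ and $\de_1u\ge c\,\omega^*(x_1)$. In particular $u>0$ there. On the opposite half-axis $\de_2u<0$. Also $\nabla u(0)=0$.

Extend $u$ evenly in $x_2$. Let $\psi(x_1):=u(x_1,0)$ for small $x_1\le0$, and $\psi(x_1):=0$ for $x_1>0$. By Step 1, $\psi'$ has modulus $C\omega$, and we extend $\psi$ to $\R$ with the same property. Set
\[
\Phi(x):=(x_1,x_2,x_3+\psi(x_1)),\qquad\OO=\{x_2=0,\ x_3\le\psi(x_1)\},\qquad E:=\{x_3\le u\}.
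\]
Then $\Phi$ satisfies \eqref{eq.Phi}, and $\OO\subset E$ near the origin.

\smallskip\noindent{\bf Step 3: minimality.}
The field $X:=(-\nabla u,1)/\sqrt{1+|\nabla u|^2}$ has unit length and is divergence free in $\{\pm x_2>0\}$. On $\{x_2=0\}$ its second component has traces $\pm k(x_1)$. Here $0\le k\le1$, and $k=0$ for $x_1\ge0$.

Let $E'$ be a competitor in a small ball $U$, and let $\chi^\pm$ be the traces of $\chi_{E'}$ on $\{x_2=0\}$. The divergence theorem in the two half-balls gives
\begin{align*}
\HH^2(\de^*E'\cap U\setminus\{x_2=0\})-\HH^2(\de E\cap U)&\ge\int_{\{x_2=0\}\cap U}k\,(\chi^++\chi^--2\chi_E)\\
&\ge-\int_{\OO\cap U}(2-\chi^+-\chi^-).
\end{align*}
In the last step we used that $E\cap\{x_2=0\}$ coincides with $\OO$ where $k>0$. The last integral is exactly the contribution of $\OO$ to $\FF(E';U)$. Hence $\FF(E';U)\ge\HH^2(\de E\cap U)=\FF(E;U)$, and $E$ is a minimizer.
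\end{proof}

\end{document}
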